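# Finite-time corner formation for the two-dimensional Navier–Stokes equations with density-dependent viscosity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that regular density patches of the unforced two-dimensional inhomogeneous Navier–Stokes equations can become singular in finite time. For any two distinct positive viscosities, and for any densities, vacuum included, there is a nearly circular $C^{1,\alpha}$ patch whose boundary develops a corner. The energy and the blow-up time can be arbitrarily small. Thus Lions' density patch problem, which has a positive answer in $C^{1,\alpha}$ for constant viscosity, has a negative answer for small $\alpha$ as soon as the viscosity varies.

## 1. Introduction

In a bounded smooth domain $\Omega\subset\mathbb R^2$, consider

$$
\begin{gathered}
\partial_t\rho+\operatorname{div}(\rho u)=0,\qquad \operatorname{div}u=0,\qquad u|_{\partial\Omega}=0,\\
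\partial_t(\rho u)+\operatorname{div}(\rho u\otimes u)-\operatorname{div}(2\mu(\rho)\mathbb Du)+\nabla P=0,
\end{gathered}\tag{1.1}
$$

where $\mathbb Du=\frac12(\nabla u+\nabla u^T)$. A *patch solution* has $(\rho,\mu)=(\rho_+,\mu_+)$ in a transported domain $D(t)$ and $(\rho,\mu)=(\rho_-,\mu_-)$ outside it. We treat these four constants as independent parameters. Lions [L] constructed global weak solutions of (1.1) and asked whether the boundary of a patch keeps its regularity.

### Known results

For **constant viscosity**, regularity is global for large data.

- Huang and Wang [HW1] proved this for strong solutions with vacuum, including the MHD case.
- The $C^{1,\alpha}$ regularity of a patch persists for every $0<\alpha<1$. This is due to Gancedo and García-Juárez [GG1] for positive densities, and to Danchin and Mucha [DM] with vacuum.

For **variable viscosity**, the global regularity results require smallness.

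- Desjardins [D], and recently Peng and Wang [PW], obtain additional regularity of weak solutions when $\mu$ has small oscillation.
- Huang and Wang [HW2] obtain strong solutions when $\nabla\mu(\rho_0)$ is small.
- Paicu and Zhang [PZ] propagate $H^{5/2}$ interfaces for small viscosity jumps.
- Gancedo and García-Juárez [GG2] propagate $C^{1,\alpha}$ interfaces for every $\alpha\in(0,1)$ if the jump is below a threshold chosen after $\alpha$ and the data. The paper [GGL] allows vacuum.
- Liao and Zimmermann [LZ] allow large jumps across $W^{2,2+\epsilon}$ interfaces for small data.

Global regularity without smallness is recorded as open in [LZ, PW]. The splash singularities of [CCFGG] concern a single fluid with a free surface, so that $\mu_-=0$. To my knowledge, no finite-time singularity was known for (1.1) in two dimensions with viscosity bounded above and below.

### The result

Put
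$$\lambda=\frac{\mu_--\mu_+}{\mu_-+\mu_+}.$$
Section 2 defines compatible data and regular solutions, and proves local existence and uniqueness. A regular solution has a $C^{1,\alpha}$ interface and a Lipschitz velocity that is $C^{1,\alpha}$ up to the interface on each side.

**Theorem 1.** *Let $\Omega$ have an axis of symmetry, and let $B\Subset\Omega$ be a disc centred on it. Let $\rho_\pm\ge0$, not both zero, and let $\mu_\pm>0$ be distinct. For every $\varepsilon\in(0,1)$ there is $c>0$ such that the following holds whenever $0<\alpha\le c|\lambda|$.*

*There are symmetric compatible data $(D_0,u_0)$, with $\partial D_0$ smooth except at one point and within $\varepsilon$ of $\partial B$ in $C^{1,\alpha}$, whose regular solution has maximal existence time $T^*\le\varepsilon$. Moreover:*

1. *$\displaystyle\int_0^{T^*}\|\nabla u\|_{L^\infty}\,dt=\infty$, although $\|u\|_{H^1}+\|\partial_tu+u\cdot\nabla u\|_{H^1}\le\varepsilon$ on $(0,T^*)$.*

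2. *As $t\uparrow T^*$, the interface converges to a Lipschitz Jordan curve with a corner. More precisely, let $s$ be arclength from the singular point. The tangent angle $\phi(s)$ is odd, and for all small $s>0$,*
$$1-\varepsilon\le\frac{4\lambda}{\pi\alpha}\,\phi(s)\le1+\varepsilon .$$

*The constant $c$ is uniform for $\mu_\pm$ in compact subsets of $(0,\infty)$.*

The theorem covers Lions' case $\rho_0=\mathbf 1_{D_0}$ whenever $\mu(0)\ne\mu(1)$. Taking the magnetic field to be zero, it also applies to the variable-viscosity MHD system formulated in [HW1]. It shows that, in a bounded domain, no smallness condition on the viscosity jump alone gives global regularity for all $C^{1,\alpha}$ patches.

The exponent $\alpha$ is small, and the proof uses this. **The theorem does not decide whether $C^\infty$ interfaces or smooth densities can blow up.**

### The mechanism

A slight corner of the interface amplifies the ambient strain. If $E(s)$ is the compression rate at distance $s$ from the symmetry point, we prove precise versions of
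$$s\,\partial_sE\approx-\frac{4\lambda}{\pi}\phi E,\qquad (\partial_t+u\cdot\nabla)\phi\approx2E\phi .$$
Compression steepens the interface, and the steeper interface amplifies the compression.

Isolating a leading strain integral follows Kiselev and Šverák [KS], and using a small Hölder exponent follows Elgindi [E]. We control inertia by estimates of Hoff's type [H] that remain valid up to the singular time.

## 2. Regular solutions

Let $0<\alpha\le1/4$, and let $D\Subset\Omega$ be bounded by a $C^{1,\alpha}$ Jordan curve. Its *character* consists of the length, the $C^{1,\alpha}$ norm of the arclength parametrization, the chord-arc constant, and $\operatorname{dist}(D,\partial\Omega)^{-1}$.

Let $Y$ be the space of functions that are $C^\alpha$ on $\overline D$ and on $\overline{\Omega\setminus D}$ separately. We write $(\nabla v)_{ij}=\partial_jv_i$. Pressures have mean zero.

### Standard estimates

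Suppose $v\in H_0^1$ solves
$$-\operatorname{div}(2\mu\mathbb Dv)+\nabla p=f+\operatorname{div}G,\qquad\operatorname{div}v=g.$$

**(S) Transmission Schauder estimate.** With a constant depending on $\alpha$ and the character,
$$\|\nabla v\|_Y+\|p\|_Y\le C(\|f\|_3+\|G\|_Y+\|g\|_Y).$$
For a straight interface this is contained in [CDX]. After flattening and rescaling a short arc, all coefficients differ from the straight ones by a small amount in $C^\alpha$. The general case follows by the usual perturbation and localization.

**(M) Meyers estimate** [GM]. There are $r\in(2,3]$ and $C$, depending only on $\Omega$ and the bounds for $\mu$, such that
$$\|\nabla v\|_r+\|p\|_r\le C(\|f\|_2+\|G\|_r+\|g\|_r).$$

**(B) Bogovskii operator** [GHH]. On a bounded Lipschitz domain $O$, the divergence has a bounded right inverse $\mathcal B_O:L^2_0(O)\to H^1_0(O)$ that also satisfies $\|\mathcal B_Og\|_2\le C\|g\|_{(H^1(O))'}$.

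### Definitions and local theory

Data $(D_0,u_0)$, with $u_0\in H^1_0$ divergence free, are *compatible* if there are $P_0\in L^2$ and $b_0\in H^1_0$ such that
$$\operatorname{div}(2\mu_0\mathbb Du_0)-\nabla P_0=\rho_0b_0,\qquad\operatorname{div}b_0=\operatorname{tr}(\nabla u_0)^2.\tag{2.1}$$
The field $b_0$ is the initial acceleration. By (S), $\nabla u_0$ and $P_0$ belong to $Y$.

Let $X=\mathrm{id}+\int_0^tv$ be the flow, let $(v,p)=(u,P)\circ X$, and write $A=\operatorname{adj}\nabla X=I+N$. In two dimensions $N=\operatorname{adj}\int_0^t\nabla v$ is linear in $v$. System (1.1) becomes
$$\rho_0v_t=\operatorname{div}\big[(\mu_0(\nabla vA+A^T\nabla v^T)-pI)A^T\big],\qquad\operatorname{div}(Av)=0.\tag{2.2}$$

Let $O=\Omega$ if both densities are positive. Otherwise let $O$ be the phase of positive density. A solution on $[0,T^*)$ is *regular* if, on every compact time interval:

- $v\in C_t^{3/4}H^1_0\cap C_t^{5/4}L^2(O)$;
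- $p=p_1+p_2$, where $p_1\in C_t^{3/4}L^2$, $p_2\in C_t^{1/4}H^1$, and $\nabla p_2=0$ outside $O$;
- $(\nabla v,p)$ is bounded in $Y$;
- $v(0)=u_0$, $p(0)=P_0$, and $v_t(0)=b_0$ on $O$.

These conditions define a norm, with an infimum over the splittings of $p$.

**Proposition 2.** *Compatible data have a unique maximal regular solution. Its lifespan is bounded below in terms of $\alpha$, the character of $D_0$, and $\|b_0\|_{H^1}$. Moreover, $v_t\in C([0,T^*);L^3(O))$, and $(\nabla v,p)$ is a smooth $Y$-valued function of $t>0$.*

**Proof.** *Step 1: a divergence corrector.* There is a bounded right inverse $\mathcal B:L^2_0(\Omega)\to H^1_0(\Omega)$ of the divergence such that
$$\|\mathcal B\operatorname{div}W\|_{L^2(O)}\le C\|W\|_{L^2(O)}\quad\text{if }W\cdot n|_{\partial\Omega}=0.\tag{2.3}$$
Without vacuum this is (B). Otherwise, let $O'$ be the vacuum phase. Let $\mathsf E$ be an extension operator from $O'$ to $\Omega$, bounded on $L^2$ and $H^1$, with $\mathsf E1=1$. Define $g^\sharp$ by
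$$\int_\Omega g^\sharp\varphi=\int_Og\,(\varphi-\mathsf E\varphi).$$
Then $g^\sharp$ has mean zero and equals $g$ on $O$. If $g=\operatorname{div}W$, then $\|g^\sharp\|_{(H^1)'}\le C\|W\|_{L^2(O)}$. Take $\mathcal Bg=\mathcal B_\Omega g^\sharp+\mathcal B_{O'}(g-g^\sharp)$.

*Step 2: the linear problem.* On $[0,T]$, with $T\le1$, consider
$$\rho_0v_t-\operatorname{div}(2\mu_0\mathbb Dv)+\nabla p=f+\operatorname{div}G,\qquad\operatorname{div}v=g.$$
Assume that $f$ is supported in $O$ and that
$$f\in C_t^{1/4}L^2(O),\qquad G,g\in C_t^{3/4}L^2,\qquad\mathcal Bg\in C_t^{5/4}L^2(O).$$
Assume also that these properties persist after extension by zero to $t<0$.

Subtracting $\mathcal Bg$ reduces the problem to $g=0$. For $|\arg\zeta|<3\pi/4$ and for $\zeta$ near $0$, Lax–Milgram gives the resolvent estimate
$$\langle\zeta\rangle\|\hat v\|_{L^2(O)}+\langle\zeta\rangle^{1/2}\|\nabla\hat v\|_2\le C\big(\|\hat f\|_2+\langle\zeta\rangle^{1/2}\|\hat G\|_2\big).$$
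Cauchy's estimates give the corresponding symbol bounds on the imaginary axis. An operator-valued symbol of order $-j$ maps $C_t^k$ to $C_t^{k+j}$ when both exponents are positive nonintegers [A]. We therefore obtain a unique causal solution
$$v\in C_t^{5/4}L^2(O)\cap C_t^{3/4}H^1_0\subset C_t^{13/12}L^3(O),$$
with bounds independent of $T$. The inclusion follows by interpolation.

The pressure is determined by
$$\langle p,h\rangle=\langle2\mu_0\mathbb Dv+G,\nabla\mathcal Bh\rangle+\langle\rho_0v_t-f,\mathcal Bh\rangle.$$
By (2.3), the two terms give $p_1$ and $p_2$ of the required kind.

*Step 3: contraction.* Move all terms containing $N$ in (2.2) to the right, and apply Step 2 to $(v-u_0-tb_0,\ p-P_0)$. Work in a ball of radius $K$ in the regular class, with the prescribed initial values. For large $K$ this ball contains $(u_0+te^{t\Delta}b_0,P_0)$.

The matrix $N$ is Lipschitz in time with values in $Y$ and vanishes at $t=0$. Hence $\|N\|_{C_t^{3/4}Y}\le CKT^{1/4}$.

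By Piola's identity, $\operatorname{div}(p_2N^T)=N^T\nabla p_2$, and we put this term in $f$. The other nonlinear stress terms, together with $2t\mu_0\mathbb Db_0$, go in $G$. By (2.1), the divergence datum is $\operatorname{div}W$, where
$$W=-Nv-t\,u_0\cdot\nabla u_0,\qquad W_t=-Nv_t-\big[\operatorname{adj}(\nabla v)v-\operatorname{adj}(\nabla u_0)u_0\big].$$
The bracket vanishes initially and is bounded in $C_t^{3/4}L^2$. Also $\operatorname{div}W=-\operatorname{tr}(N\nabla v)-t\operatorname{div}b_0$. Thus all data in Step 2, and their Lipschitz constants with respect to $(v,p)$, are $O_K(T^{1/4})$.

The full nonlinear stress and $\operatorname{tr}(N\nabla v)$ are $O_K(T)$ in $Y$, with the same bound on their Lipschitz constants. Estimate (S), applied at each time with force $\rho_0v_t\in L^3$, therefore controls the remaining norm. We obtain a contraction for large $K$ and small $T$.

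*Step 4: smoothness in time.* We use Angenent's parameter trick [An]. For $\kappa$ near $1$, the function $(v,p)(\kappa t)$ solves the same problem with $(\rho_0,N,b_0)$ replaced by $(\rho_0/\kappa,\kappa N,\kappa b_0)$. The fixed point depends smoothly on $\kappa$. This gives smoothness for $t>0$.

In particular, the solution at each positive time provides compatible data. Relabelling and restarting gives the unique maximal solution. ∎

## 3. Amplification of strain by the interface

After scaling, assume that the symmetry axis is $\{x_1=0\}$ and that $B$ is the unit disc centred at $(0,1)$. Identify $\mathbb R^2$ with $\mathbb C$. All curves and vector fields below are symmetric under $x\mapsto-\bar x$.

**From now on, constants depend only on $\Omega$, $\rho_\pm$ and the bounds for $\mu_\pm$, unless indicated. They never depend on $\alpha$.**

With $r$ from (M), define $r_*$ and $\sigma$ by
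$$\frac1{r_*}+\frac1r=\frac12,\qquad\sigma=\frac1{2r_*}\le\frac1{12}.$$
Put $\Lambda(s,s')=\max(s/s',s'/s)$. A positive function $h$ is *tempered* if $h(s')\le h(s)\Lambda(s,s')^\sigma$.

We use the modulus
$$\omega(d)=d^{1/2}+\alpha d^\alpha\quad(d\le1),\qquad\omega(d)=\omega(1)\quad(d>1).$$
It is nondecreasing, and $\omega(d)/d$ is nonincreasing. The factor $\alpha$ makes its Dini integral uniform: $\int_0^1\omega(x)\,dx/x=3$.

Parametrize $\Gamma=\partial D$ counterclockwise by arclength $s\in\mathbb R/2L\mathbb Z$, with $\gamma(0)$ on the axis. Write
$$\gamma'=e^{i\phi},\qquad\phi(s)=\pi s/L+\chi(s),$$
where $\chi$ is odd and periodic. Call $\Gamma$ *$\delta$-round* if $|L-\pi|+|\gamma(0)|\le\delta$ and there is a tempered gauge $h:(0,L]\to(0,\delta]$ such that
$$|\chi(s)|\le h(s),\qquad|\chi(s')-\chi(s)|\le h(s)\,\omega(|s'-s|/s)\quad\text{for }|s'-s|\le s/2.\tag{3.1}$$
For small $\delta$, these curves are uniformly chord-arc and stay away from $\partial\Omega$.

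### The boundary equation

Let $u\in H_0^1$ solve
$$\operatorname{div}(2\mu\mathbb Du)-\nabla P=F,\qquad\operatorname{div}u=0.\tag{3.2}$$
Let $\mathcal S$ be the planar Stokeslet, put $\bar\mu=(\mu_++\mu_-)/2$, and define
$$z=(1+\lambda)u+2\lambda\,\mathcal S*\operatorname{div}(2\mathbf 1_D\mathbb Du).\tag{3.3}$$
This is a version of the good unknown used in [D, LZ]. It is divergence free, and $\bar\mu\Delta z-F$ is a gradient. Its values on $\partial\Omega$ are smooth, with norms bounded by $C\|\nabla u\|_2$. Constant-coefficient Stokes theory gives
$$\|z\|_{W^{2,k}}\le C\|F\|_k,\qquad k=3,8.\tag{3.4}$$

Let $U=u\circ\gamma$. Green's formula states that $\mathcal S*\operatorname{div}(2\mathbf 1_D\mathbb Du)=\mathcal DU-\mathbf 1_Du$, where
$$\mathcal DU(x)=\frac1\pi\int(e_\theta\otimes e_\theta)\,U(s')\,\partial_{s'}\theta\,ds'$$
is the Stokes double layer. Here $\theta=\arg(\gamma(s')-x)$ and $e_\theta=(\cos\theta,\sin\theta)$. Hence
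$$z=(\mu/\bar\mu)u+2\lambda\mathcal DU.\tag{3.5}$$
Averaging the two traces gives the classical equation $z=U+2\lambda\,\mathrm{p.v.}\,\mathcal DU$ on $\Gamma$; compare [RA].

Set
$$V=e^{-i\phi}U',\qquad Z=e^{-i\phi}(z\circ\gamma)'.$$
Then $\operatorname{Re}V$ is the stretching rate of $\Gamma$, and $\operatorname{Im}V$ is its rotation rate. Differentiate the boundary equation, use
$$\partial_s(e_\theta\otimes e_\theta\,\partial_{s'}\theta)=\partial_{s'}(e_\theta\otimes e_\theta\,\partial_s\theta),$$
and integrate by parts. This gives
$$V=Z+\lambda\mathcal TV,\qquad\mathcal TV(s)=\frac2\pi\int\frac{\xi_2\,\xi}{|\xi|^4}\,\big(R\cdot U'(s')\big)\,ds',\tag{3.6}$$
where
$$R=\gamma(s')-\gamma(s),\qquad\xi=\xi_1+i\xi_2=e^{-i\phi(s)}R.$$
The kernels are weakly singular, so smooth approximation justifies the calculation for $\gamma,U\in C^{1,\alpha}$.

**Lemma 3.** *There is $\delta_0>0$ such that, for every $\delta_0$-round curve,*
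$$\sup_{|s|\le L}|s|^\sigma|V(s)|+\|\nabla u\|_{r_*}+\|P\|_{r_*}\le C\|F\|_3.$$

**Proof.** For the circle of length $2L$, the operator in (3.6) is
$$\mathcal T_0V(s)=\frac1{2L}\int\big(e^{i\pi(s'-s)/L}V(s')+\overline{V(s')}\big)\,ds'.$$
It has norm one on $L^2$ and maps $L^2$ to $L^\infty$. Since $|\lambda|<1$, the operator $I-\lambda\mathcal T_0$ is invertible in the norm $\sup|s|^\sigma|V|$.

Let $d$ be the distance from $s$ to $s'$ along the curve. By (3.1), both $\xi/d$ and $\phi(s')-\phi(s)$ differ from their values on the circle by at most $C\delta\,\omega(d/|s|)$. The kernels therefore differ by at most $C\delta\,\omega(d/|s|)/d$.

Splitting into $d\le|s|/2$, $|s'|\ge2|s|$, and the remainder gives
$$\int\frac{\omega(d/|s|)}d\,|s'|^{-\sigma}ds'\le C|s|^{-\sigma}.$$
Thus, in the weighted norm,
$$\|\mathcal T-\mathcal T_0\|\le C\delta.\tag{3.7}$$
Together with (3.4), this proves the bound for $V$.

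Integrating by parts in the double layer gives, off $\Gamma$,
$$|\nabla\mathcal DU(x)|\le C\int\frac{|V(s)|}{|x-\gamma(s)|}\,ds\le C\|F\|_3\operatorname{dist}(x,\Gamma)^{-\sigma}.$$
Since $\sigma r_*<1$, (3.5) bounds $\nabla u$ in $L^{r_*}$. The pressure bound follows from (3.2). ∎

### The leading strain

Assume now that $F\in L^8$. For $0<s\le L$, put $R_0(s)=\gamma(s)-\gamma(0)$ and define
$$E(s)=-\partial_1z_1(\gamma(0))-\frac{2\lambda}\pi\int_s^L\frac{\operatorname{Im}(R_0^2)\,(R_0\cdot U')}{|R_0|^4}\,ds'.$$
We measure errors with the two tempered functions
$$m(s)=h(s)+s^\sigma,\qquad M(s)=s^\sigma\|z\|_{C^{1,1/2}}+\sup_{0<s'\le L}\frac{|V(s')|}{\Lambda(s,s')^\sigma}.$$

**Lemma 4.** *Let $\Gamma$ be $\delta_0$-round. Fix $0<s\le L$ and write $m=m(s)$, $M=M(s)$. For $|s_1-s|\le s/2$,*
$$V(s_1)=-E(s)e^{-2i\phi(s_1)}+\mathcal R(s_1),$$
*where*
$$
\begin{gathered}
|\mathcal R|\le CmM,\qquad|\operatorname{Im}\mathcal R|\le Cm^2M,\\
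|\operatorname{Im}\mathcal R(s_1)-\operatorname{Im}\mathcal R(s)|\le Cm^2M\,\omega(|s_1-s|/s).
\end{gathered}\tag{3.8}
$$
*Moreover, with $\langle\phi\rangle_s=s^{-1}\int_0^s\phi$,*
$$sE'(s)=\frac{4\lambda}\pi\Big(\langle\phi\rangle_s\operatorname{Re}V(s)+O(m^2|V(s)|)\Big)=O(mM).\tag{3.9}$$

**Proof.** By (3.1) and temperedness, $\int_0^s|\phi|^j\le Csm^j$ for $j=1,2$. On $[s/4,7s/4]$, the function $\phi$ is $O(m)$, and its increments over distance $d$ are $O(m\omega(d/s))$.

Put $\ell=|s_1-s|$. For the last bound in (3.8) we may assume $\ell\le s/8$. We split (3.6) into three parts.

*The regular part.* By symmetry, $\nabla z(\gamma(0))$ is diagonal and trace free. Replacing $\nabla z$ by this matrix in $Z$ gives $\partial_1z_1(\gamma(0))e^{-2i\phi(s_1)}$. The error is at most $Cs^{1/2}\|z\|_{C^{1,1/2}}$, and its increment has the additional factor $\omega(\ell/s)$. Since $3\sigma\le1/2$, it satisfies (3.8).

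*The near part.* This is the integral over $|s'|\le4s$, or over the whole curve if $4s\ge L$. If $d$ is the distance along the curve to the evaluation point, then
$$|\xi_2|\le Cm\,d\,\omega(d/s),\qquad\int_{\rm near}\frac{\omega(d/s)}d\,|V(s')|\,ds'\le CM.\tag{3.10}$$
The integrand contains one factor $\xi_2$, and its imaginary part contains two. This proves the first two bounds in (3.8).

For the increment, the region $d\le2\ell$ contributes at most
$$Cm^2M\int_0^{3\ell}\omega(x/s)^2\,\frac{dx}x\le Cm^2M\omega(\ell/s).$$
In the region $d>2\ell$, changing the evaluation point changes $R$ by at most $\ell$ and changes $\xi_2$ by at most $Cm\,d\,\omega(\ell/s)$. The imaginary part of the integrand therefore changes by at most
$$Cm^2|V|\left(\frac{\omega(\ell/s)\,\omega(d/s)}d+\frac{\ell\,\omega(d/s)^2}{d^2}\right)\le Cm^2|V|\,\omega(\ell/s)\,\frac{\omega(d/s)}d .$$
Now (3.10) proves the third bound.

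*The far part.* Let $I(y,\varphi)$ be the integral over $4s\le|s'|\le L$, computed with
$$R=\gamma(s')-\gamma(y),\qquad\xi=e^{-i\varphi}R,\qquad0\le y\le3s/2,\quad|\varphi|\le Cm.$$
In this region,
$$|R|\simeq|s'|,\qquad|\xi_2|\le Cm(|s'|/s)^\sigma|s'|,\qquad|\partial_y\xi_2|\le|\phi(y)|+|\varphi|.$$
Also $|V(s')|\le M(|s'|/s)^\sigma$. Differentiating under the integral and using $3\sigma<1$ gives
$$|\partial_yI|\le C(m+|\phi(y)|)\frac Ms,\qquad|\partial_y\operatorname{Im}I|\le Cm(m+|\phi(y)|)\frac Ms.$$
Furthermore $\partial_\varphi\operatorname{Im}I=-2\operatorname{Re}I$. These three facts show that $I(s_1,\phi(s_1))-I(0,\phi(s_1))$ satisfies (3.8).

To evaluate $I(0,\varphi)$, use $\xi_2\xi=(\xi^2-|\xi|^2)/(2i)$. Under $s'\mapsto-s'$, the factor $R_0\cdot U'$ changes sign and $R_0^2$ is conjugated. Hence
$$I(0,\varphi)=\frac2\pi e^{-2i\varphi}\int_{\min(4s,L)}^L\frac{\operatorname{Im}(R_0^2)\,(R_0\cdot U')}{|R_0|^4}\,ds'.$$
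The main terms thus add up to $-E(\min(4s,L))\,e^{-2i\phi(s_1)}$.

*Conclusion.* We have
$$R_0(s)=s\big(1+i\langle\phi\rangle_s+O(m^2)\big),\qquad R_0\cdot U'=s\big(\operatorname{Re}V+O(m|V|)\big).$$
This proves (3.9). It follows that $E(\min(4s,L))-E(s)$ is a real number of size $O(mM)$. Its product with $e^{-2i\phi(s_1)}$ satisfies (3.8), which completes the proof. ∎

### A compressing flow

**Lemma 5.** *For $D=B$, there is a symmetric divergence-free $b_*\in C_c^\infty(\Omega)$ such that the solution of (3.2) with $F=\rho b_*$ has $V_*(0)=-1$.*

**Proof.** Choose a nonzero $\psi\in C_c^\infty$, odd in $x_1$, with $x_1\psi\ge0$. Take its support in the half-plane $\{\pm x_2>0\}$ corresponding to a phase of density $\rho_\pm>0$. Set $b=\ell^{-1}(\nabla^\perp\psi)(x/\ell)$. For small $\ell$, this field is supported in that phase.

As $\ell\to0$, we have $\|b\|_{3/2}\to0$, so $\|u\|_{H^1}\to0$. The Stokes problem for $z$ then gives
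$$z=\frac{\rho_\pm}{\bar\mu}\,\ell\,(\nabla^\perp\Delta^{-1}\psi)(x/\ell)+o(1)\quad\text{in }C^1.$$
Thus $Z\to0$ in $L^2(\partial B)$, whereas
$$Z(0)\to\frac{\rho_\pm}{\pi\bar\mu}\int\frac{x_1x_2}{|x|^4}\,\psi\,dx\ne0.$$
Since $V=Z+\lambda\mathcal T_0(I-\lambda\mathcal T_0)^{-1}Z$, the real number $V(0)$ is nonzero for small $\ell$. Multiply $b$ by a suitable constant. ∎

Fix this flow, with its associated fields $u_*$, $z_*$ and $V_*$.

**Lemma 6.** *There are $s_0,\delta_1>0$ with the following property. If $\Gamma$ is $\delta_1$-round and $\|z-z_*\|_{C^{1,1/2}}\le\delta_1$, then*
$$E(s)\ge\tfrac12(s/s_0)^\sigma,\qquad M(s)\le CE(s)\qquad(0<s\le s_0).$$

**Proof.** Let $K=1+\|z_*\|_{C^{1,1/2}}+\|V_*\|_\infty$. We choose $s_0$ small first and $\delta_1$ afterwards.

By (3.7), $V(s)-V_*(\pi s/L)\to0$ uniformly on $[s_0,L]$ as $\delta_1\to0$. We may therefore assume that $|V|\le K$ there, that $|V(s_0)+1|\le1/10$, and that $m\le\beta:=2s_0^\sigma$ on $(0,s_0]$.

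For $s,s'\le s_0$, Lemma 4 and integration of (3.9) give
$$|V(s')|\le|E(s)|+C\beta M(s)\Lambda(s,s')^\sigma.$$
Insert this in the definition of $M$ and absorb the small term. We obtain
$$M(s)\le2|E(s)|+4K(s/s_0)^\sigma.$$
For small $s_0$, Lemma 4 at $s_0$ now gives $E(s_0)\ge3/4$.

Decrease $s$ from $s_0$. As long as $E\ge\frac12(s/s_0)^\sigma$, we have $M\le10KE$, and hence $|sE'|\le CK\beta E\le\sigma E$. This implies the stronger bound $E\ge\frac34(s/s_0)^\sigma$. The lemma follows by continuity. ∎

## 4. Uniform control of inertia

A dot denotes the material derivative. Put $b=\dot u$. At each time, a regular solution satisfies (3.2) with $F=\rho b$.

**Lemma 7.** *Suppose that $\|\nabla b_0\|_2\le\eta$, with $\eta$ sufficiently small, and that the interface is $\delta_0$-round on $[0,t_1]$, where $t_1\le1$. Then on this interval*
$$\|u\|_{W^{1,r_*}}+\|b\|_{H^1}\le C\eta,\qquad\|z(t)-z(0)\|_{C^{1,1/2}}\le C\eta\,t^\vartheta,$$
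*for an absolute constant $\vartheta>0$.*

**Proof.** Set
$$y=\|\nabla b\|_2,\qquad Q=|\nabla u|+|P|,\qquad g=\operatorname{tr}(\nabla u)^2,$$
$$H=(2\mu\mathbb Du-PI)\nabla u^T,\qquad\Pi=\dot P+\mu g.$$
Lemma 3 gives
$$\|Q\|_{r_*}\le C\|\rho b\|_3\le Cy.\tag{4.1}$$

A trace-free $2\times2$ matrix has a scalar square, so $(\nabla u)^2=\frac g2I$. Differentiate the weak momentum equation against transported test functions. This gives
$$\rho\dot b=\operatorname{div}(2\mu\mathbb Db-\Pi I-H).\tag{4.2}$$
We also have
$$\operatorname{div}b=g,\qquad\dot g=2\operatorname{tr}(\nabla u\nabla b),\qquad\operatorname{div}\dot b=3\operatorname{tr}(\nabla u\nabla b).$$
Proposition 2 justifies these calculations for $t>0$.

*The initial time.* Let $\tilde b=b_0\circ X^{-1}$ and $k=\operatorname{div}(b-\tilde b)$. On some initial interval, whose length may depend on $\alpha$, we have
$$\|\nabla\tilde b\|_2+\|\rho b\|_3+\|Q\|_{r_*}\le C\eta.$$
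Moreover, $\sqrt\rho\,(b-\tilde b)$ and $k$ tend to zero in $L^2$ as $t\downarrow0$, and
$$\|\dot k\|_{4/3}=\|2\operatorname{tr}(\nabla u\nabla b)+\operatorname{tr}(\nabla\tilde b\nabla u)\|_{4/3}\le C\eta(y+\eta).$$

Test (4.2) with $b-\tilde b$, and write $\int\dot Pk=\frac d{dt}\int Pk-\int P\dot k$. Integrate from $t'$ to $t$, use Korn's and Young's inequalities, and let $t'\downarrow0$. The result is $\int_0^ty^2\le C\eta^2t$. Therefore
$$\liminf_{t\downarrow0}y(t)\le C\eta.\tag{4.3}$$

*Propagation.* Test (4.2) with $\dot b$, and put
$$\mathcal E=\int\big(\mu|\mathbb Db|^2-H:\nabla b\big).$$
We have $\nabla\dot b=(\nabla b)^{\boldsymbol\cdot}+\nabla b\nabla u$ and $|\dot H|\le CQ(|\nabla b|+|\Pi|+Q^2)$. Hence
$$\mathcal E'+\int\rho|\dot b|^2\le C\int Q\,(|\nabla b|+|\Pi|+Q^2)\,|\nabla b|.$$
Since $2r\le r_*$, estimate (M) applied to (4.2) gives
$$\|\nabla b\|_r+\|\Pi\|_r\le C\big(\|\sqrt\rho\,\dot b\|_2+y^2\big).$$
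Hölder's inequality with exponents $(r_*,r,2)$, followed by Young's inequality, now yields $\mathcal E'\le Cy^4$.

By Korn's inequality and (4.1), $\mathcal E\simeq y^2$ while $y$ is small. Starting from (4.3), a continuity argument gives $y\le C\eta$ up to $t_1$.

*The field $z$.* We have $\|u_t\|_2\le C\eta$. For $S=\mathbf 1_D\mathbb Du$,
$$\partial_tS=\mathbf 1_D(\mathbb Db-\tfrac g2I)-\partial_j(u_jS).$$
The operator $\mathcal S*\operatorname{div}$ has order $-1$, so (3.3) gives $\|z_t\|_2\le C\eta$. Interpolate with the bound $\|z\|_{W^{2,8}}\le C\eta$ from (3.4). ∎

## 5. Proof of Theorem 1

We choose a small $\epsilon$, then a small label $a_1$, then a small time $T_0$, and finally $\alpha$. Write
$$\nu=4|\lambda|/\pi,\qquad\varsigma=\operatorname{sgn}\lambda,\qquad q_0(a)=\epsilon a^\alpha.$$
We assume from the outset that $\alpha\le\min(\sigma/10,\ \nu\epsilon/2)$.

### Step 1. Initial data

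Take a cutoff $\zeta_0$ equal to $1$ on $[0,1/2]$ and to $0$ on $[1,\pi]$. Take a nonzero bump $\zeta_1\ge0$ supported in $(1,2)$. On $[0,\pi]$ put
$$\chi_0=\varsigma q_0\zeta_0+\kappa\zeta_1,$$
and extend it oddly and periodically. By the intermediate value theorem, some $\kappa=O(\epsilon)$ gives $\int_0^\pi\cos(a+\chi_0)\,da=0$.

The curve
$$\gamma_0(a)=\int_0^ae^{i(a'+\chi_0(a'))}\,da'$$
is then closed. It is smooth away from $a=0$ and within $C\epsilon$ of $\partial B$ in $C^{1,\alpha}$. Let $D_0$ be its interior. For an absolute constant $K_0\ge1$,
$$|\chi_0(a)|\le K_0q_0(a),\qquad|\chi_0(a')-\chi_0(a)|\le K_0q_0(a)\,\omega(|a'-a|/a)$$
whenever $|a'-a|\le a/2$. In particular, the curve is $C\epsilon$-round.

Let $u[b]$ solve (3.2) for $D_0$ with $F=\rho_0b$. Symmetrize $\mathcal B_\Omega$ by averaging it with its reflection. By Lemma 3, the map
$$b\mapsto\epsilon b_*+\mathcal B_\Omega\operatorname{tr}(\nabla u[b])^2$$
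is a contraction on a ball of radius $C\epsilon$ of symmetric fields in $H^1_0$. Its fixed point is $b_0=\epsilon b_*+O(\epsilon^2)$. Set $u_0=u[b_0]$. These data are compatible.

Since $|D_0\triangle B|\le C\epsilon$, the energy estimate for (3.2) shows that $u_0/\epsilon\to u_*$ in $H^1$ as $\epsilon\to0$. By (3.3), (3.4) and interpolation,
$$z(0)/\epsilon\to z_*\quad\text{in }C^{1,1/2},\tag{5.1}$$
uniformly in $\alpha$. The corresponding regular solution is symmetric, by uniqueness.

### Step 2. The bootstrap assumptions

Let $s(a,t)$ be the arclength from the particle labelled $0$ to the particle labelled $a$, and let $J=\partial_as$. We regard $\phi$, $\chi$ and $E$ also as functions of $(a,t)$. At fixed $a$,
$$\partial_t\log J=\operatorname{Re}V,\qquad\partial_t\phi=\operatorname{Im}V,\qquad\partial_ts=\int_0^s\operatorname{Re}V\,ds'.\tag{5.2}$$
Define
$$q(a,t)=q_0(a)\,(a/s)^2.$$

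Suppose that the following hold on $[0,t_1]$, where $t_1<\min(T_0,T^*)$, for $0<a\le\pi$ and $|a'-a|\le a/4$:
$$
\begin{gathered}
q\le8\epsilon,\qquad|\log(aJ/s)|\le\sigma/10,\qquad|L-\pi|+|\gamma(0)|\le\epsilon,\\
|\chi(a)|\le2K_0q(a),\qquad|\chi(a')-\chi(a)|\le2K_0q(a)\,\omega(|a'-a|/a).
\end{gathered}\tag{5.3}
$$
They hold initially with room to spare. The best constants in them depend continuously on $t<T^*$. Indeed, $J$ and $\chi$ are continuous in time with values in $C^\alpha$, and $\omega(d)\ge\alpha d^\alpha$ for $d\le1$. It therefore suffices to improve every bound in (5.3).

The bound on $aJ/s$ gives
$$\left|\frac{\partial\log q}{\partial\log s}\right|=\left|(2+\alpha)\frac s{aJ}-2\right|\le\frac\sigma2,\qquad ca^2\le s\le Ca^{1/2}.\tag{5.4}$$
It also shows that relative increments in $a$ and in $s$ agree within a factor of two when $|a'-a|\le a/4$. Thus the interface is $C\epsilon$-round with gauge $Cq$.

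Lemma 7 applies with $\eta=C\epsilon$. By (5.1), Lemma 6 applies to $u/\epsilon$ if $\epsilon$ and $T_0$ are small.

From (5.4), $q\ge c\epsilon s^{\sigma/2}$. We can therefore fix $a_1=a_1(\epsilon)\le1/4$, independently of $\alpha$, such that for $a\le a_1$,
$$s\le s_0,\qquad s\le\epsilon q,\qquad m\le Cq,\qquad M\le CE,\qquad E\ge\tfrac\epsilon2(s/s_0)^\sigma.\tag{5.5}$$

### Step 3. The region $a\ge a_1$

Here Lemmas 3 and 7 bound $M$ by $C(\epsilon)$. By Lemma 4 and (5.2), the time derivatives of
$$\log s,\qquad\log J,\qquad\chi,\qquad\frac{\chi(a')-\chi(a)}{\omega(|a'-a|/a)}$$
are bounded by $C(\epsilon)$. The same holds for the time derivatives of $L$ and $\gamma(0)$.

Since $q_0\ge\epsilon a_1$ in this region, a sufficiently small $T_0=T_0(\epsilon)\le\epsilon$ improves all bounds in (5.3) there. We also arrange that
$$2\int_0^tE(a_1,t')\,dt'\le1.\tag{5.6}$$

### Step 4. The region $a\le a_1$

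For $0<s'\le s$, Lemma 4 and (3.9) give
$$\operatorname{Re}V(s')=-E(s)+O\big(m(s)M(s)(s/s')^{2\sigma}\big).$$
Using (5.2) and (5.5), we obtain
$$
\begin{gathered}
\partial_t\log J=-E(1+O(q)),\qquad\partial_t\log s=-E(1+O(q)),\\
\partial_t\log q=2E(1+O(q)).
\end{gathered}\tag{5.7}
$$
In particular $\partial_tq\ge qE$, so
$$\int_0^tqE\,dt'\le8\epsilon.\tag{5.8}$$
This makes every error integrable in time, however large $\int E\,dt$ becomes.

Write $\Delta\phi=\phi(a')-\phi(a)$ and $\omega=\omega(|a'-a|/a)$. The imaginary parts in Lemma 4 give
$$\partial_t\phi=2E\phi+O(q^2E),\qquad\partial_t\Delta\phi=2E\Delta\phi+O(q^2E\omega).$$
Combining these with (5.7),
$$\Big|\partial_t\log\frac{aJ}s\Big|+\Big|\partial_t\frac\phi q\Big|+\Big|\partial_t\frac{\Delta\phi}{q\omega}\Big|\le CqE.$$
By (5.8), each of these three quantities changes by $O(\epsilon)$. The difference $\phi-\chi=\pi s/L$ contributes only $O(\epsilon)$ to the last two, because $s\le\epsilon q$. For small $\epsilon$, this improves the bounds on $aJ/s$ and $\chi$ in (5.3).

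It also gives
$$aJ/s=1+O(\epsilon),\qquad\phi=\varsigma q(1+O(\epsilon)).\tag{5.9}$$
The logarithmic derivative in (5.4) is now $O(\epsilon)$, so $\langle\phi\rangle_s=\varsigma q(1+O(\epsilon))$.

Introduce
$$\Theta(a,t)=2\int_0^tE(a,t')\,dt',\qquad\tilde q=q_0e^\Theta.$$
By (5.7) and (5.8), $q=\tilde q(1+O(\epsilon))$. Hence (3.9) becomes
$$a\,\partial_aE=-\nu(1+O(\epsilon))\,\tilde qE.\tag{5.10}$$
Since $\partial_t\tilde q=2E\tilde q>0$, we can integrate (5.10) in time and keep the relative error. This gives
$$a\,\partial_a\Theta=-\nu(1+O(\epsilon))(\tilde q-q_0),\tag{5.11}$$
or equivalently
$$a\,\partial_a\log\tilde q=\alpha-\nu(1+O(\epsilon))(\tilde q-q_0).\tag{5.12}$$

For $t<T^*$, $\tilde q\to0$ as $a\downarrow0$. Thus $\tilde q$ attains its maximum on $(0,a_1]$, and $\partial_a\tilde q\ge0$ at that point. By (5.12),
$$\max\tilde q\le\epsilon+2\alpha/\nu\le2\epsilon.\tag{5.13}$$
So $q\le3\epsilon$, which improves the last remaining bound. All the estimates above therefore hold for $t<\min(T_0,T^*)$.

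### Step 5. Blow-up

Put
$$E_0(t)=E(0+,t)=-\operatorname{Re}V(0,t),\qquad\Theta_0(t)=2\int_0^tE_0\,dt'.$$
Integrate (5.10) and (5.11) over $(0,a_1)$, and use (5.6). For small $\epsilon$,
$$\log\frac{E_0}{E(a_1)}\ge\frac{3\nu}4\int_0^{a_1}\tilde q\,\frac{da}a,\qquad\Theta_0-1\le\frac{3\nu}2\int_0^{a_1}(\tilde q-q_0)\,\frac{da}a.$$
We have $\int_0^{a_1}q_0\,da/a=\epsilon a_1^\alpha/\alpha$. Take $\alpha$ so small that $a_1^\alpha\ge2/3$. Since $E(a_1)\ge c(\epsilon)$ by (5.5), it follows that
$$\Theta_0'\ge c(\epsilon)\,e^{\nu\epsilon/(2\alpha)}\,e^{\Theta_0/2},\qquad\Theta_0(0)=0.$$
Consequently
$$\min(T_0,T^*)\le C(\epsilon)\,e^{-\nu\epsilon/(2\alpha)}.$$
If $\alpha/|\lambda|$ is sufficiently small in terms of $\epsilon$, the right side is less than $T_0$. Hence $T^*<T_0$. Every restriction placed on $\alpha$ follows from a single condition $\alpha\le c(\epsilon)|\lambda|$.

Suppose that $\Theta_0$ remained bounded as $t\uparrow T^*$. By (5.11), $0\le\Theta\le\Theta_0$. Then $J$ and $s/a$ would stay bounded above and below, and $q/a^\alpha$ would stay bounded. By (5.3), the character of the interface would stay bounded. Lemma 7 bounds $\|b\|_{H^1}$, so Proposition 2 would continue the solution beyond $T^*$. This is impossible. Therefore
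$$\Theta_0(t)\to\infty\qquad(t\uparrow T^*).\tag{5.14}$$
Since $E_0\le C\|\nabla u\|_\infty$, this and Lemma 7 prove assertion 1.

### Step 6. The corner

The velocity is bounded, so the parametrized interfaces converge uniformly as $t\uparrow T^*$. The bounds of Step 3 hold on every compact set of labels away from $0$, so $J$ and $\phi$ converge locally uniformly there. By (5.3), the limit is a Lipschitz Jordan curve that is $C^1$ away from $a=0$.

Relations (5.9) and (5.11)–(5.13) remain valid at $t=T^*$. Let $C_1\epsilon$ bound the relative error in (5.12). We claim that, at this time and for every $a\in(0,a_1)$,
$$\frac\alpha{\nu(1+C_1\epsilon)}\le\tilde q(a)\le q_0(a)+\frac\alpha{\nu(1-C_1\epsilon)}.\tag{5.15}$$

Suppose the lower bound fails at some point. By (5.12), it continues to fail as $a$ decreases, and $\tilde q$ decays at least like a positive power of $a$. Then $\int_0^{a_1}\tilde q\,da/a<\infty$. By (5.11), $\Theta(\cdot,T^*)$ is bounded, contrary to (5.14).

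Suppose the upper bound fails at some point. As $a$ decreases, $q_0$ decreases and, by (5.12), $\tilde q$ increases. Thus $\tilde q$ grows at least like a negative power of $a$, contrary to (5.13).

This proves (5.15). Since $q_0(a)\to0$, relation (5.9) gives
$$\phi(a,T^*)=(1+O(\epsilon))\,\frac{\pi\alpha}{4\lambda}$$
for all sufficiently small $a>0$. The angle is odd, so the curve has a corner at $a=0$. Taking $\epsilon$ small in terms of $\varepsilon$ completes the proof. ∎

## References

[A] H. Amann, Operator-valued Fourier multipliers, vector-valued Besov spaces, and applications, *Math. Nachr.* 186 (1997).

[An] S. Angenent, Nonlinear analytic semiflows, *Proc. Roy. Soc. Edinburgh A* 115 (1990).

[CCFGG] A. Castro, D. Córdoba, C. Fefferman, F. Gancedo, J. Gómez-Serrano, Splash singularities for the free boundary Navier–Stokes equations, *Ann. PDE* 5 (2019).

[CDX] J. Choi, H. Dong, L. Xu, Gradient estimates for Stokes and Navier–Stokes systems with piecewise DMO coefficients, arXiv:2105.05429.

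[D] B. Desjardins, Regularity results for two-dimensional flows of multiphase viscous fluids, *Arch. Ration. Mech. Anal.* 137 (1997).

[DM] R. Danchin, P. B. Mucha, The incompressible Navier–Stokes equations in vacuum, *Comm. Pure Appl. Math.* 72 (2019).

[E] T. Elgindi, Finite-time singularity formation for $C^{1,\alpha}$ solutions to the incompressible Euler equations on $\mathbb R^3$, *Ann. of Math.* 194 (2021).

[GG1] F. Gancedo, E. García-Juárez, Global regularity of 2D density patches for inhomogeneous Navier–Stokes, arXiv:1612.08665.

[GG2] F. Gancedo, E. García-Juárez, Global regularity of 2D Navier–Stokes free boundary with small viscosity contrast, *Ann. Inst. H. Poincaré C* 40 (2023).

[GGL] F. Gancedo, E. García-Juárez, P. Luna-Velasco, On 2D Navier–Stokes free boundary: nonnegative density and small viscosity contrast, arXiv:2507.09333.

[GHH] M. Geissert, H. Heck, M. Hieber, On the equation div $u=g$ and Bogovskii's operator in Sobolev spaces of negative order, *Oper. Theory Adv. Appl.* 168 (2006).

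[GM] M. Giaquinta, G. Modica, Nonlinear systems of the type of the stationary Navier–Stokes system, *J. Reine Angew. Math.* 330 (1982).

[H] D. Hoff, Global solutions of the Navier–Stokes equations for multidimensional compressible flow with discontinuous initial data, *J. Differential Equations* 120 (1995).

[HW1] X. Huang, Y. Wang, Global strong solution to the 2D nonhomogeneous incompressible MHD system, *J. Differential Equations* 254 (2013).

[HW2] X. Huang, Y. Wang, Global strong solution with vacuum to the two dimensional density-dependent Navier–Stokes system, *SIAM J. Math. Anal.* 46 (2014).

[KS] A. Kiselev, V. Šverák, Small scale creation for solutions of the incompressible two-dimensional Euler equation, *Ann. of Math.* 180 (2014).

[L] P.-L. Lions, *Mathematical Topics in Fluid Mechanics, Vol. 1*, Oxford University Press, 1996.

[LZ] X. Liao, R. Zimmermann, Global-in-time well-posedness for the two-dimensional incompressible Navier–Stokes equations with freely transported viscosity coefficient, arXiv:2409.06517.

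[PW] Y. Peng, H. Wang, On regularity and stability results of global weak solutions to two-dimensional Navier–Stokes equations with density-dependent viscosity and vacuum, arXiv:2611.12759.

[PZ] M. Paicu, P. Zhang, Striated regularity of 2-D inhomogeneous incompressible Navier–Stokes system with variable viscosity, *Comm. Math. Phys.* 376 (2020).

[RA] J. M. Rallison, A. Acrivos, A numerical study of the deformation and burst of a viscous drop in an extensional flow, *J. Fluid Mech.* 89 (1978).
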